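\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title[THE UNITARY RANK OF FIBERED SURFACES]{ON THE UNITARY RANK AND THE RELATIVE IRREGULARITY OF FIBERED SURFACES}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the flat part of the Hodge bundle of a non-isotrivial family of curves of genus $g$ has rank at most $\frac23g+2$. The coefficient $\frac23$ is optimal. In particular the relative irregularity is at most $\frac23g+2$, which lowers the leading coefficient in Xiao's bound $(5g+1)/6$.
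\end{abstract}

\maketitle

\section{Introduction}

A basic question about a varying family of curves is how much of its Hodge structure can stay constant. Let $f:S\to B$ be a morphism with connected fibers from a smooth complex projective surface onto a smooth curve, with general fiber of genus $g\geq2$. The relative irregularity $q_f=q(S)-g(B)$ is the dimension of the fixed part of the Jacobians of the fibers. The unitary rank $u_f$ is the rank of the largest subbundle of $f_*\omega_{S/B}$, over the smooth locus of $f$, that is preserved by the Gauss--Manin connection. If $f$ is semistable, this is the rank of the unitary summand in Fujita's decomposition of $f_*\omega_{S/B}$ \cite{fuj78,cd17}. Holomorphic $1$-forms on $S$ are closed, so $q_f\leq u_f$.

Xiao proved that $q_f\leq(5g+1)/6$ for every non-isotrivial $f$ \cite{xia87a}, and that $q_f\leq(g+1)/2$ if $B=\mathbb{P}^1$ \cite{xia87b}. He expected the second bound to hold over any base. Since Pirola's example with $g=4$ and $q_f=3$ \cite{pir92}, the expectation has taken the following form.

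\begin{conjecture}[\cite{bgn18}]\label{conj}
If $f$ is not isotrivial, then $q_f\leq\lceil(g+1)/2\rceil$.
\end{conjecture}

The same statement for $u_f$ is false \cite{lu19}, which raises the problem of finding the correct linear bound for the unitary rank. We solve that problem up to the additive constant.

\begin{theorem}\label{main}
Let $f:S\to B$ be a non-isotrivial fibration of genus $g\geq2$. Then
$$q_f\leq u_f\leq\frac{2g}{3}+2.$$
For every $g$ divisible by $3$ there is a non-isotrivial fibration of genus $g$ with $u_f\geq2g/3$.
\end{theorem}

\begin{corollary}\label{rigid}
Let $\mathcal{C}\to Y$ be a smooth family of projective curves of genus $g\geq2$ over an irreducible variety, and let $\phi:\mathcal{C}\to J$ be a morphism to an abelian variety. Assume that no $\phi(\mathcal{C}_y)$ lies in a translate of a proper abelian subvariety. If $\dim J>\frac23g+2$, then the curves $\phi(\mathcal{C}_y)$ are translates of one another.
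\end{corollary}

We do not prove Conjecture \ref{conj}. By the second part of Theorem \ref{main}, a proof of it must use more about the fixed part than its flatness.

Chen, Lu and Zuo \cite{clz16} extended the bound $(5g+1)/6$ to $u_f$. Barja, Gonz\'alez-Alonso and Naranjo \cite{bgn18} proved $q_f\leq g-c_f$, where $c_f$ is the Clifford index of the general fiber, and Gonz\'alez-Alonso, Stoppino and Torelli \cite{gst19} proved $u_f\leq g-c_f$. The last two bounds are better than ours when $c_f$ exceeds about $g/3$, and say little when $c_f$ is small. Our examples are not new. They are among the cyclic covers studied by Catanese and Dettweiler \cite{cd16}, and such covers are the source of the large unitary summands in \cite{lu19}. What is new is the upper bound.\\

Here is an outline of the argument. Let $C$ be the geometric generic fiber and $V\subset H^0(C,K_C)$ the flat subspace. As in \cite{bgn18,gst19}, we lift $V$ to sections of the rank two bundle $E=\Omega^1_S|_C$ and study a line subbundle of $E$. We take one of maximal degree, an idea used by Green and Lazarsfeld \cite{gl86} for projective normality. If $E$ is semistable, it suffices to bound $h^0(E)$ (Section 3).

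In general $h^0(E)$ can be much larger than $\dim V$ (cf. \cite{gt21}), so flatness has to be used to higher order. If $E$ is unstable, the destabilizing subbundle defines a foliation, that is, a derivation $\partial$ of the function field of $C$, with few poles. A form in $V$ that vanishes to high order at the poles can be differentiated many times without leaving $V$. This restricts the vanishing orders of $V$ periodically (Section 4). The resulting count proves the theorem unless a certain linear series is composed with a cover $C\to C'$ of degree at most $7$. In that case the foliation induces a web on the family of curves $C'$, and the forms of trace zero are approximate abelian relations of this web. We bound them by adapting the proof of Bol's bound for the rank of a web \cite{pp15} (Section 5).

\section{Preliminaries}

\subsection{Notation and conventions}
Let $\kk$ be an algebraic closure of $\mathbb{C}(B)$. We fix a non-constant $t\in\mathbb{C}(B)$ and extend $d/dt$ to $\kk$. Until Section 6, a \textbf{curve} is smooth, connected and projective over $\kk$, and dimensions are taken over $\kk$. We write $C=S\times_B\operatorname{Spec}\kk$, $F=\kk(C)$ and $K=K_C$. We use additive notation for line bundles, and $x^+=\max(x,0)$. A regular $1$-form on a curve that is the differential of a rational function is zero; we use this repeatedly.

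\subsection{Linear series and vector bundles}
Let $M$ be a divisor on $C$ with $h^0(M)=c+1\geq2$. The map given by $|M|$ factors through a finite morphism $\pi:C\to C'$ onto the normalization of its image. The moving part of $|M|$ is the pullback of a complete base point free series of dimension $c$ on $C'$, which maps $C'$ birationally. We call $\pi$ the \textbf{cover associated to} $M$.

\begin{lemma}\label{castelnuovo}
Let $C'$ be a curve of genus $g'$ with a complete base point free series of degree $d'$ and dimension $c\geq1$ that maps $C'$ birationally.
\begin{enumerate}
\item A general member is reduced, and any $c$ of its points impose independent conditions on the series.
\item If $d'<2c$, then $g'=d'-c$.
\item If $d'<3c$, then $g'\leq2(d'-c)$ and $g'\leq d'+1$. If $d'<3c-1$, then $g'\leq d'$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $c=1$, then $d'=1$ and $g'=0$. Let $c\geq2$. Part (1) is the general position theorem and (2) follows from Clifford's theorem; see \cite[Chapter III]{acgh}. Castelnuovo's bound, proved in the same chapter, is $g'\leq\sum_{j\geq1}(d'-1-j(c-1))^+$. For $d'<3c$ it reads
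$$g'\leq(d'-c)+(d'-2c+1)^++(d'-3c+2)^+.$$
If $d'=3c-1$, the right side is $3c$. Otherwise the last term is zero and the middle one is at most $\min(d'-c,c-1)$. This gives (3).
\end{proof}

\begin{theorem}[Segre--Nagata \cite{nag70}]\label{nagata}
A vector bundle $E$ of rank two on a curve of genus $g$ has a line subbundle of degree at least $(\deg E-g)/2$.
\end{theorem}

\subsection{The Gauss--Manin connection}
Let $\nabla$ be the Gauss--Manin derivative along $d/dt$ on $H^1_{\rm dR}(C/\kk)$. Let $V\subset H^0(K)$ be the largest $\nabla$-stable subspace, and put
$$q=\dim V=u_f,\qquad r=g-q.$$
The inequality to be proved is
\begin{equation}\label{goal}
3q-2g=q-2r\leq6.
\end{equation}

Let $E$ be the pullback of $\Omega^1_S$ to $C$. It is an extension
\begin{equation}\label{ks}
0\to\OO_C\,dt\to E\to K\to0
\end{equation}
whose class is the Kodaira--Spencer class. As $f$ is not isotrivial, the extension does not split. Up to sign, the coboundary $H^0(K)\to H^1(\OO_C)$ is $\nabla$ followed by the projection to $H^1(\OO_C)$. It therefore kills $V$, and
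\begin{equation}\label{lift}
h^0(E)\geq q+1.
\end{equation}

A \textbf{lift} is a derivation $\partial$ of $F$ that extends $d/dt$. It acts on $\Omega^1_{F/\kk}$ by $\partial(x\,dy)=(\partial x)\,dy+x\,d(\partial y)$. By Manin's description of the connection \cite{man63}, if $a$ is a regular form, then $\partial a$ is a form of the second kind with class $\nabla a$. Hence for each $a\in V$ there is a function $\varphi_a\in F$, unique modulo $\kk$, with
\begin{equation}\label{manin}
\partial a=\nabla a+d\varphi_a.
\end{equation}
The map $a\mapsto\varphi_a\in F/\kk$ is $\kk$-linear, and $\partial a\in V$ if and only if $\varphi_a\in\kk$.

For $z\in F\setminus\kk$, let $\partial_0$ be the unique lift with $\partial_0z=0$. If $z$ is a local parameter at a point, then $\partial_0$ acts on Laurent series in $z$ by differentiating the coefficients, so it does not lower orders of vanishing. Every lift satisfies $\partial=\partial_0+(\partial z)\,d/dz$, and so
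\begin{equation}\label{local}
\partial(\beta\,dz)=(\partial_0\beta)\,dz+d(\beta\,\partial z).
\end{equation}

\section{Sections of a semistable cotangent bundle}

The only information on $V$ used in this section is (\ref{lift}). We begin with a consequence of the fact that any cover $C\to C'$ varies together with $C$.

\begin{lemma}\label{split}
Let $\pi:C\to C'$ have degree $m\geq2$, and let $g'$ be the genus of $C'$. Then $\pi_*E$ has a direct summand $E_0$ of rank $2m-2$, carrying a perfect alternating pairing $E_0\otimes E_0\to K_{C'}$, such that
$$q\leq g'+h^0(E_0).$$
\end{lemma}

\begin{proof}
After a finite base change and shrinking the base, $\pi$ spreads out to a finite morphism between smooth families of curves. Let $E'$ be the analogue of $E$ for $C'$. The trace of $1$-forms gives $\Tr:\pi_*E\to E'$ with $\Tr\circ\pi^*=m$. Thus $\pi_*E=E'\oplus E_0$, where $E_0=\ker\Tr$.

The wedge product $E\otimes E\to K$ is perfect. By duality for finite morphisms, so is $(\alpha,\beta)\mapsto\Tr(\alpha\wedge\beta)$ on $\pi_*E$. The summands are orthogonal because $\Tr(\pi^*\alpha\wedge\beta)=\alpha\wedge\Tr\beta$. Finally $h^0(E')\leq g'+1$, and we apply (\ref{lift}).
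\end{proof}

\begin{proposition}\label{semistable}
If $E$ is semistable, then $q-2r\leq3$.
\end{proposition}

\begin{proof}
Let $A\subset E$ be a line subbundle of maximal degree $d$, and put $n=h^0(A)-1$. By Theorem \ref{nagata} and semistability, $(g-2)/2\leq d\leq g-1$. The sequence
\begin{equation}\label{maximal}
0\to A\to E\to K-A\to0
\end{equation}
gives $q+1\leq h^0(A)+h^0(K-A)=2n+1+g-d$, that is,
\begin{equation}\label{cliff}
r\geq d-2n.
\end{equation}
If $d\geq6n$, then $3r\geq2d\geq g-2$ and we are done. So let $d<6n$; in particular $n\geq1$. Let $\pi:C\to C'$ be the cover associated to $A$, let $m$ be its degree, and let $g'$ be the genus of $C'$. Let $Z$ be the fixed part of $|A|$, and write $d=md'+\deg Z$.

\medskip
\emph{Case 1: $m\geq3$.} Here $d'<2n$, so $g'=d'-n$. Take $E_0$ from Lemma \ref{split}. Let $G$ be a general line bundle on $C'$ of degree $\lfloor d/m\rfloor+1$. This degree exceeds $g'$, so $G$ is generated by two sections. Since $\deg\pi^*G>d$, we have $h^0(E_0(-G))=0$. The pairing on $E_0$ gives $\chi(E_0)=0$ and $h^1(E_0(G))=0$, so $h^0(E_0(G))=(2m-2)\deg G$. From
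$$0\to E_0(-G)\to E_0^{\oplus2}\to E_0(G)\to0$$
we get $h^0(E_0)\leq(m-1)\deg G$. Hence
$$q\leq g'+(m-1)\Big(\frac dm+1\Big),\qquad r\geq d-2d'+2g'\geq(m-2)\frac dm+2g'.$$
As $d\geq m$, it follows that $q-2r\leq m-1-(m-3)d/m\leq2$.

\medskip
\emph{Case 2: $m=2$.} Here $d'<3n$, so $g'\leq2(d'-n)\leq r$. The bundle $E_0$ has rank two and determinant $K_{C'}$. If $h^0(E_0)\leq g'+1$, then $q\leq2r+1$. Otherwise let $L\subset E_0$ be the line subbundle spanned by a non-zero section. Then $h^0(L)+h^0(K_{C'}-L)>g'+1$, so $h^0(K_{C'}-L)=0$ by Clifford's theorem. Thus $h^0(E_0)=\deg L+1-g'$. There is a non-zero map $\pi^*L\to E$, so $2\deg L\leq d$. We obtain $q\leq d/2+1\leq(g+1)/2$, and $3q-2g\leq3$.

\medskip
\emph{Case 3: $m=1$.} Then $n\geq2$. Since $d'\leq g-1$, Lemma \ref{castelnuovo} gives $d'\geq3n-1$. By (\ref{cliff}),
\begin{equation}\label{bir}
r\geq n+\deg Z-1.
\end{equation}
Let $U$ be the image of $H^0(E)$ in $H^0(K-A)$, so that $\dim U\geq q-n$. It is non-zero, since otherwise $dt$ would be a nowhere vanishing section of $A$. We estimate the subspace $H^0(A)\cdot U$ of $H^0(K)$ from both sides.

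Let $\varepsilon\in H^1(2A-K)=H^0(2K-2A)^*$ be the class of (\ref{maximal}). It annihilates $U\cdot H^0(K-A)$. The coboundary $H^0(K-2A)\to H^1(\OO_C)=H^0(K)^*$ sends $s$ to the functional $\omega\mapsto\varepsilon(s\omega)$, so its image annihilates $H^0(A)\cdot U$. By maximality of $d$, no non-zero section of $E(-A)$ has a zero. Hence $h^0(E(-A))\leq2$, and the kernel of the coboundary has dimension at most $1$. Therefore
$$\dim H^0(A)\cdot U\leq g-h^0(K-2A)+1.$$

Now let $G$ be a sum of $n-1$ general points. By Lemma \ref{castelnuovo}(1), the pencil $\Pi=H^0(A-G)\subset H^0(A)$ has base divisor $Z+G$. By the base point free pencil trick, the kernel of $\Pi\otimes U\to H^0(K)$ embeds in $H^0(K-2A+Z+G)$. This space has dimension at most $h^0(K-2A)+\deg Z$, because $G$ imposes independent conditions on $|2A|$. Moreover $\Pi\cdot U$ vanishes on $G$, while $G$ imposes $n-1$ conditions on $H^0(A)\cdot U$. Thus
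$$\dim H^0(A)\cdot U\geq2(q-n)-h^0(K-2A)-\deg Z+n-1.$$
The two estimates give $n+\deg Z\geq q-r-2$, and (\ref{bir}) yields $q-2r\leq3$.
\end{proof}

\section{Vanishing orders at the poles of a foliation}

In this section and the next we assume that $E$ is unstable. Let $A\subset E$ be a line subbundle of degree at least $g$. The induced map $A\to K$ is non-zero. Its divisor of zeros $P=\sum e_pp$ has degree at most $g-2$, and $P\neq0$ because (\ref{ks}) does not split.

Let $\partial$ be the lift annihilated by $A$. If $z$ is a local parameter at $p$, then $A$ is generated near $p$ by a form $z^{e_p}dz-h\,dt$, where $h$ is regular, and is a unit if $e_p>0$. So $\partial z=hz^{-e_p}$. For a non-zero form $a$ regular at $p$, formula (\ref{local}) gives
\begin{equation}\label{drop}
\ord_p\partial a=\ord_pa-(e_p+1)\qquad\text{if }e_p>0\text{ and }\ord_pa\neq e_p.
\end{equation}
Comparing (\ref{manin}) with (\ref{local}), we also see that
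\begin{equation}\label{pole}
\text{for }a\in V,\text{ the order of the pole of }\varphi_a\text{ at }p\text{ is }(e_p-\ord_pa)^+.
\end{equation}

\begin{lemma}\label{stable}
Let $W\subset H^0(K)$ be a $\partial$-stable subspace and let $p\in\Supp P$. Then $\ord_pa\equiv e_p \pmod{e_p+1}$ for all non-zero $a\in W$, and $3\dim W\leq2g$.
\end{lemma}

\begin{proof}
If the congruence failed, then by (\ref{drop}) some $\partial^ia$ would have a pole. It follows that $\dim W\leq\gamma$, where $\gamma$ is the number of Weierstrass gaps at $p$ divisible by $e_p+1$.

We finish with a count that is familiar for even gaps. Let $s$ be the least non-gap not divisible by $e_p+1$. To a gap $j$ divisible by $e_p+1$ assign $j-1$ if $j<s$, and $j-s$ if $j>s$. The result is a gap not divisible by $e_p+1$, and each value is taken at most twice. Hence $\gamma\leq2(g-\gamma)$.
\end{proof}

So (\ref{goal}) holds if $V$ is $\partial$-stable, and from now on we assume that it is not. Let $D\neq0$ be the least effective divisor that bounds the poles of all the $\varphi_a$. By (\ref{pole}), $D\leq P$. The series $|D|$ is base point free, since a general $\varphi_a$ has polar divisor exactly $D$. Put
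$$\delta=\deg D\leq g-2,\qquad c=h^0(D)-1\geq1.$$
Let $\pi:C\to C'$ be the cover associated to $D$. Let $m$ be its degree, $g'$ the genus of $C'$, and $\delta'=\delta/m\geq c$.

Let $R$ be the reduced divisor with the same support as $D$, and set
$$T=\sum_{p\in\Supp D}(e_p+1)p,\qquad Z=T-R-D\geq0,\qquad X_i=iT+Z\quad(i\geq0).$$
For an effective divisor $X$, write $V(-X)=V\cap H^0(K-X)$. By (\ref{pole}),
\begin{equation}\label{first}
V=V(-Z),\qquad V':=\{a\in V\mid\partial a\in V\}=V(-Z-D).
\end{equation}
The map $a\mapsto\varphi_a$ embeds $V/V'$ in $H^0(D)/\kk$, so $\dim V/V'\leq c$. Since $h^0(K-D)=g-\delta+c$, we get
\begin{equation}\label{rdelta}
r\geq\delta-2c.
\end{equation}
The next lemma says that the constraints (\ref{first}) recur with period $T$.

\begin{lemma}\label{periodic}
For every $i\geq0$ we have $V(-iT)=V(-X_i)$ and
$$\dim V(-X_i)/V(-X_i-D)\leq c.$$
\end{lemma}

\begin{proof}
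Let $0\neq a\in V(-iT)$. By (\ref{first}), (\ref{drop}) and induction on $j$, we have $\partial^ja\in V$ and
$$\ord_p\partial^ja=\ord_pa-j(e_p+1)\qquad(0\leq j\leq i,\ p\in\Supp D).$$
In particular $\partial^ja\in V'$ for $j<i$. Since $\partial^ia$ vanishes on $Z$, the form $a$ vanishes on $X_i$. By the Leibniz rule, $a\mapsto\partial^ia$ induces a $\kk$-linear map $V(-X_i)\to V/V'$. The formula for the orders shows that its kernel is $V(-X_i-D)$.
\end{proof}

For a divisor $M$, put $\rho(M)=h^0(M)-h^0(M-D)$. This is the number of conditions imposed on $H^0(M)$ by a general $\Gamma\in|D|$. It is zero only if $h^0(M)=0$.

\begin{lemma}\label{rho}
\begin{enumerate}
\item If $h^0(M'-M)>0$, then $\rho(M)\leq\rho(M')$.
\item $\rho(M+D)+\rho(K-M)=\delta$.
\item If $\rho(M)>0$, then $\rho(M+D)\geq\min(\delta',\rho(M)+c-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), multiply by a non-zero section of $M'-M$; it has no zero on a general $\Gamma$. Part (2) is Riemann--Roch.

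Part (3) is Castelnuovo's argument. Write $\Gamma=\pi^{-1}(\Gamma')$ and $h=\min(\rho(M),\delta'-c+1)$. Choose $h$ points of $\Gamma$ that impose independent conditions on $H^0(M)$, and distinct points $y_1,\dots,y_{c-1}\in\Gamma'$ lying under none of them. By Lemma \ref{castelnuovo}(1), for $0\leq j\leq c-1$ there is $\lambda_j\in H^0(D)$ whose zeros on $\Gamma$ are exactly the points over $y_1,\dots,y_j$. Let $s\in H^0(M)$ have no zero on $\Gamma$. The restrictions to $\Gamma$ of $\lambda_0s,\dots,\lambda_{c-2}s$ and of $\lambda_{c-1}H^0(M)$ span a space of dimension at least $c-1+h$.
\end{proof}

We now compare $V$ with $H^0(K)$ one period at a time. Define
\begin{align*}
h_i&=\rho(K-X_i),\\
h_i'&=h^0(K-X_i-D)-h^0(K-X_i-D-R),\\
\sigma_i&=3\dim V(-X_i)-2h^0(K-X_i).
\end{align*}
Let $N\geq1$ be the least integer with $h^0(K-X_N)=0$. Then $h_i=\sigma_i=0$ for $i\geq N$. Since $R\leq D$ and $X_{i+1}\geq X_i+D+R$, Lemma \ref{rho}(1) gives
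\begin{equation}\label{mono}
\max(h_i',h_{i+1})\leq\rho(K-X_i-D)\leq h_i.
\end{equation}
It also gives $h_i'+h_{i+1}\leq h^0(K-X_i-D)-h^0(K-X_i-2D-R)$, and hence
\begin{equation}\label{two}
h_i'+h_{i+1}\leq\rho(K-X_i-D)+\rho(K-X_i-2D).
\end{equation}

Note that $X_i+D+R=(i+1)T$. By Lemma \ref{periodic}, passing from $i$ to $i+1$ lowers $\dim V(-X_i)$ by at most $\min(c,h_i)+h_i'$. It lowers $h^0(K-X_i)$ by at least $h_i+h_i'$. Therefore
\begin{equation}\label{step}
\sigma_i-\sigma_{i+1}\leq3\min(c,h_i)+h_i'-2h_i\leq\min(3c-h_i,\,2c).
\end{equation}
Finally put $w=g-h^0(K-Z)\geq0$. Then
\begin{equation}\label{start}
q-2r=\sigma_0-2w,\qquad w+h_0\geq g-h^0(K-D)=\delta-c.
\end{equation}

\begin{proposition}\label{large}
We have
$$q-2r\leq2c+(N-1)\Big(3c-\frac\delta2\Big).$$
If $\delta\geq8c$, then $q-2r\leq0$.
\end{proposition}

\begin{proof}
Let $i,j\geq0$ with $i+j=N-2$. Then $X_i+X_j+D\leq X_{N-1}$, so $K-X_i-X_j-D$ has a non-zero section. By Lemma \ref{rho},
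$$h_i\geq\rho(X_j+D)=\delta-h_j.$$
Hence $h_0+\dots+h_{N-2}\geq(N-1)\delta/2$. Sum (\ref{step}), using the bound $3c-h_i$ for $i\leq N-2$ and the bound $2c$ for $i=N-1$. This proves the first claim, and the second follows if $N\geq3$. If $N\leq2$, then (\ref{step}) and (\ref{start}) give
$$q-2r\leq(3c-h_0)+2c-2w\leq6c-\delta.\qedhere$$
\end{proof}

\begin{proposition}\label{general}
If $\delta'\geq3c$, then $q-2r\leq4$.
\end{proposition}

\begin{proof}
We have $c\geq2$, since $c=1$ forces $\delta'=1$. Define
$$\theta(h)=\begin{cases}h&\text{if }0\leq h\leq c-1,\\ 2c+1-h&\text{if }c\leq h\leq2c-2,\\ 4&\text{if }h\geq2c-1.\end{cases}$$
Then $\theta(h)\leq\min(h+1,c+2)$. We show by descending induction that $\sigma_i\leq\theta(h_i)$ whenever $h_i<\delta'$. This is clear for $i\geq N$.

Write $h=h_i<\delta'$. By (\ref{mono}) the induction hypothesis applies to $i+1$. By Lemma \ref{rho}(3),
$$\rho(K-X_i-D)\leq(h-c+1)^+,\qquad\rho(K-X_i-2D)\leq(h-2c+2)^+.$$
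We combine these bounds with (\ref{two}) and (\ref{step}). If $h\leq c-1$, then $h_i'=h_{i+1}=0$, so $\sigma_{i+1}=0$ and $\sigma_i\leq h$. If $c\leq h\leq2c-2$, then $h_i'+h_{i+1}\leq h-c+1\leq c-1$. So $\sigma_{i+1}\leq h_{i+1}$, and
$$\sigma_i\leq3c-2h+h_i'+h_{i+1}\leq2c+1-h.$$
If $h\geq2c-1$, then $h_i'+h_{i+1}\leq2h-3c+3$, and
$$\sigma_i\leq3c-2h+h_i'+h_{i+1}+1\leq4.$$
This completes the induction.

Suppose first that $h_0<\delta'$. If $h_0\geq2c-1$, then $q-2r\leq\sigma_0\leq4$. Otherwise $\sigma_0\leq2c+1-h_0$, while $w\geq2c-h_0\geq2$ by (\ref{start}). So $q-2r<0$.

Suppose now that $h_0\geq\delta'$. Since $h_0\leq\rho(K)=\delta-c$, we have $m\geq2$ and $\delta\geq6c$. Let $j\geq1$ be the first index with $h_j<\delta'$. For $0<i<j$ we have $3c-h_i\leq0$. Thus
$$q-2r\leq(3c-h_0-2w)+\sigma_j\leq(4c-\delta)+(c+2)\leq0.\qedhere$$
\end{proof}

\section{Webs and covers of small degree}

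The following lemma is modeled on Bol's bound for the number of abelian relations of a planar web; see \cite[Chapter 2]{pp15}.

\begin{lemma}\label{bol}
Let $C_1\to C'$ be a cover of curves of degree $\ell\geq1$, and let $g'$ be the genus of $C'$. Let $\partial$ be a derivation of $\kk(C_1)$ extending $d/dt$. Assume that $\kk(C_1)=\kk(C')(\partial x)$ for some non-constant $x\in\kk(C')$. Let $W\subset H^0(K_{C_1})$ be a subspace in which $W_1=\{a\in W\mid\partial a\in W\}$ has codimension at most $c$. Then
$$\dim W\leq g'+(\ell-1)c+\binom\ell2.$$
\end{lemma}

\begin{proof}
Let $W_j=\{a\in W\mid\partial^ia\in W\text{ for all }i\leq j\}$. By the Leibniz rule $W_j$ is a subspace, and $\partial^j$ induces a linear map $W_j\to W/W_1$ with kernel $W_{j+1}$. Hence
$$W^0=\{a\in W_{\ell-1}\mid\Tr a=0\}$$
has codimension at most $(\ell-1)c+g'$ in $W$. Here $\Tr$ is the trace to $C'$. It remains to show that $\dim W^0\leq\binom\ell2$.

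Put $\psi=\partial x$, and let $\partial_0$ be the extension of $d/dt$ with $\partial_0x=0$. It preserves $\kk(C')$ and commutes with the trace. If $\beta\,dx$ has trace zero, then (\ref{local}) gives $\Tr\partial(\beta\,dx)=d\Tr(\beta\psi)$. This vanishes as soon as $\partial(\beta\,dx)$ is regular. By induction,
\begin{equation}\label{traces}
\Tr\partial^ia=0\qquad(a\in W^0,\ 0\leq i\leq\ell-1).
\end{equation}

For all but finitely many $y\in C'$, the function $x$ is regular and \'etale at $y$, the cover has $\ell$ distinct points $p_1,\dots,p_\ell$ over $y$, and $\psi$ takes distinct finite values $\psi_1,\dots,\psi_\ell$ at them. Choose such a $y$ with $x(y)\in\mathbb{C}$. Subtracting this constant from $x$ does not change $\psi$, so we may assume that $x(y)=0$.

Suppose that $a\in W^0$ vanishes to order at least $j$ at every $p_s$, say $a=(\gamma_sx^j+\cdots)\,dx$ at $p_s$. By (\ref{local}), for $i\leq j$ we have
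$$\partial^ia=\Big(\frac{j!}{(j-i)!}\,\psi_s^i\gamma_s\,x^{j-i}+\cdots\Big)dx\quad\text{at }p_s.$$
So (\ref{traces}) gives $\sum_s\psi_s^i\gamma_s=0$ for $0\leq i\leq\min(j,\ell-1)$. These equations are independent, by Vandermonde. The vector $(\gamma_s)$ therefore lies in a space of dimension $(\ell-1-j)^+$. Summing over $j\geq0$ gives $\dim W^0\leq\binom\ell2$.
\end{proof}

We return to the notation of Section 4.

\begin{proposition}\label{small}
If $\delta'<3c$ and $\delta<8c$, then $q-2r\leq6$.
\end{proposition}

\begin{proof}
Since $\delta'\geq c$, we have $m\leq7$. Lemma \ref{castelnuovo}(3) gives
\begin{equation}\label{gprime}
g'\leq2(\delta'-c)
\end{equation}
and $g'\leq\delta'+1$. As $\delta\leq g-2$, the second inequality shows that $m\geq2$.

Let $F'=\kk(C')$; it contains all the $\varphi_a$. Choose a non-constant $x\in F'$ and let $F_1=F'(\partial x)\subset F$. The field $F_1$ is $\partial$-stable. Indeed $\partial=\partial_0+(\partial x)\,d/dx$, and both $\partial_0$ and $d/dx$ preserve every field between $\kk(x)$ and $F$.

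\medskip
\emph{Case 1: $F_1\neq F$.} Then $\ell=[F_1:F']$ is a proper divisor of $m$, so $\ell\leq3$ and $m\geq2\ell$. Let $C_1$ be the curve with function field $F_1$. Let $W$ and $V^0$ be the image and the kernel of $\Tr:V\to H^0(K_{C_1})$. This trace commutes with $\partial$, so $\partial(\Tr V')\subset W$ and Lemma \ref{bol} applies to $W$. By (\ref{rdelta}) and (\ref{gprime}),
$$r\geq2\ell\delta'-2c\geq g'+2(\ell-1)c.$$
Hence $\dim W\leq r-(\ell-1)c+\binom\ell2\leq r+1$.

Let $a\in V^0$. Taking the trace of (\ref{manin}) gives $[F:F_1]\,d\varphi_a=-\Tr\nabla a$. The right side is regular, so both sides vanish. Thus $V^0$ is $\partial$-stable and contained in $V'$.

Let $\varphi\in H^0(D)$ be a non-constant function. By (\ref{first}), the forms in $\varphi V^0$ are regular. They have trace zero, since $\varphi\in F_1$. So $\varphi V^0\cap V=\varphi V^0\cap V^0$. At a pole $p$ of $\varphi$ we have $-e_p\leq\ord_p\varphi\leq-1$, and the congruence in Lemma \ref{stable} shows that this intersection is zero. Therefore $\dim V^0\leq g-q=r$, and $q\leq2r+1$.

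\medskip
\emph{Case 2: $F_1=F$.} Lemma \ref{bol} and (\ref{gprime}) give
\begin{equation}\label{web}
q\leq2(\delta'-c)+(m-1)c+\binom m2,
\end{equation}
while $r\geq m\delta'-2c$ by (\ref{rdelta}). If $m=2$, then
$$q\leq(\delta'-c)+(\delta'+1)\leq\frac r2+\frac g2,$$
that is, $q\leq2r$. If $m\geq3$, then
$$q-2r\leq\binom m2-(m-3)c-(2m-2)(\delta'-c)\leq\binom m2-(m-3)c.$$
This is at most $6$ if $m\in\{3,4\}$, if $m=5$ and $c\geq2$, and if $m\in\{6,7\}$ and $c\geq4$. If $m\in\{6,7\}$ and $c\leq3$, then $\delta\geq6c$, and Proposition \ref{large} gives $q-2r\leq2c\leq6$.

There remains $m=5$ and $c=1$. Then $\delta'=1$, $\delta=5$ and $r\geq3$, and $q\leq14$ by (\ref{web}). Suppose that $q-2r\geq7$. Then $r=3$ and $g\leq17$. Since $\deg T\geq6$ and $(N-1)\deg T\leq2g-2\leq32$, we have $N-1\leq5$. Proposition \ref{large} now gives $q-2r\leq2+\frac52$, a contradiction.
\end{proof}

\section{Proof of \ref{main} and \ref{rigid}}

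\begin{lemma}[cf. \cite{cd16,lu19}]\label{example}
Let $k\geq1$ and $n=3k+1$. The curves
$$y^n=x(x-1)(x-t),\qquad t\in\mathbb{C}\setminus\{0,1\},$$
define a non-isotrivial fibration $f$ of genus $g=3k$ with $u_f\geq2k$.
\end{lemma}

\begin{proof}
The map $x$ is a cyclic cover, totally ramified over $0,1,t,\infty$, so $g=n-1$. A curve of genus at least $2$ has finitely many automorphisms, so it occurs for only finitely many $t$. Thus the family is not isotrivial.

For $i\geq0$ and $1\leq j\leq n-1$, the form $x^iy^{-j}dx$ is regular away from the point over $\infty$, where its order is $3j-n(i+1)-1$. The regular ones are those with $i=0$ and $j\geq k+1$, and those with $i=1$ and $j\geq2k+1$. There are $3k$ of them, so they form a basis of the holomorphic forms.

Let $\mathbb{H}_j\subset R^1f_*\mathbb{C}$ be the eigensystem of the covering group for the character of $y^{-j}$. For $2k+1\leq j\leq3k$, its $(1,0)$-part has rank $2$. Its $(0,1)$-part is conjugate to the $(1,0)$-part of $\mathbb{H}_{n-j}$, which is zero because $n-j\leq k$. These $k$ local systems therefore span a flat subbundle of rank $2k$ in the Hodge bundle.
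\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The second statement is Lemma \ref{example}. For the first we must prove (\ref{goal}). If $E$ is semistable, it follows from Proposition \ref{semistable}. If $E$ is unstable, let $\partial$ be the lift of Section 4. If $V$ is $\partial$-stable, we apply Lemma \ref{stable}. Otherwise $\delta$, $\delta'$ and $c$ are defined. We then apply Proposition \ref{large} if $\delta\geq8c$, Proposition \ref{general} if $\delta'\geq3c$, and Proposition \ref{small} in the remaining case.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rigid}]
Any two points of $Y$ lie on an irreducible curve, so we may assume that $Y$ is a smooth curve. The forms in $\phi^*H^0(J,\Omega^1_J)$ are closed. Their restrictions to each fiber span a space of dimension $\dim J$, so they give a flat subbundle of that rank in the Hodge bundle. By Theorem \ref{main}, applied to a compactification, the family is isotrivial. After a finite \'etale base change it is a product $C_0\times Y$. The induced homomorphism $\operatorname{Jac}(C_0)\to J$ is then independent of $y$, so the maps $\phi|_{C_0\times\{y\}}$ differ by translations.
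\end{proof}

\end{document}
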